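\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fund}{\mathfrak{X}}
\newcommand{\Aff}{\mathcal{A}}
\newcommand{\swrz}{\mathcal{S}}
\newcommand{\Nor}{\mathcal{N}}
\newcommand{\bs}{\backslash}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Mlt}{\mathbf{G}_m}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\tr}{\operatorname{tr}}
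\newcommand{\fin}{\mathrm{fin}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\abs}[1]{\lvert #1\rvert}

\begin{document}

\title[Singularities of zeta functions of PVSs]{On the singularities of zeta functions of prehomogeneous vector spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a principal part formula for the zeta function of the prehomogeneous vector space attached to any nilpotent orbit of a reductive group over a number field. It expresses all polar terms through regularized zeta functions of nilpotent orbits of Levi subgroups. We also determine the poles of the zeta function of quadruples of quinary alternating forms over $\Q$, the space which parametrizes quintic rings. They are exactly the points $\frac12\pm\frac1d$ with $2\le d\le6$, and the pole at $\frac23$ has order four.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
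\tableofcontents

\section{Introduction}

The general theory of zeta functions of prehomogeneous vector spaces (PVSs), due to M.~Sato and Shintani \cite{SS} and F.~Sat\=o \cite{Sa}, confines the poles to a finite list of candidates given by the $b$-function. Unless the singular orbits are particularly well behaved, it says neither which candidates are poles nor what the principal parts are. These data govern the arithmetic applications, and they have been computed space by space. Examples are binary cubic forms \cite{Sh1,Wr}, quadratic forms \cite{Sh2}, and pairs of ternary quadratic forms, the main subject of Yukie's book \cite{Yu}. The usual method integrates the singular terms of the Poisson summation formula stratum by stratum, and its difficulty grows quickly with the rank. For the space which parametrizes quintic rings there are $61$ strata \cite{TY}. As far as we know, the literature does not determine its poles beyond the first one (see \cite{KY,Bh2}).

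Finis and Lapid \cite{FL} proved convergence in an explicit cone for all regular reductive PVSs, with the aim of understanding the singularities. They described the rightmost pole for spaces which have regular irreducible components and no proper special subspaces. Here we describe all the singularities for all PVSs of Dynkin--Kostant (DK) type. These are the spaces which occur in Arthur's trace formula, and they include all the examples just mentioned.

Let $G'$ be a reductive group over a number field $F$ and let $(e,2h,e^-)$ be an $\mathfrak{sl}_2$-triple in its Lie algebra. The centralizer $G$ of $h$ has an open orbit $X$ in the eigenspace $V=\{v\mid[h,v]=v\}$. Suppose for the moment that
\begin{equation}\tag{A}\label{eq: A}
G_v^\circ\text{ has no non-trivial $F$-rational character, for every }v\in X(F).
\end{equation}
For a Schwartz--Bruhat function $\phi$ on $V(\A)$ and $\lambda\in X^*(G)\otimes\C$, the zeta function is
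\begin{equation}\label{eq: zeta}
Z(\phi,\lambda)=\int_{G(F)\bs G(\A)}\sum_{v\in X(F)}\phi(g^{-1}v)\,g^{-\lambda}\,dg.
\end{equation}
Cut the dominant chamber of $G$ into simplicial cones on which no weight of $V$ changes sign. A cone $\sigma$ determines a Levi subgroup of $G'$, a projection $h_\sigma$ of $h$, a smaller PVS $V_\sigma^0$, a function $\phi_\sigma$ on it and a parameter $\lambda_\sigma$. It also determines an affine form $t_u^\sigma(\lambda)$ for each of its generators $u$. All of these are given by simple formulas in \S\ref{sec: prelim}.

\begin{theorem}\label{thm: intro}
The function
\[
Z(\phi,\lambda)+\sum_\sigma\prod_{u\in\sigma}\Big(t_u^\sigma(\lambda)+\frac{\partial}{\partial T_u}\Big)^{-1}Z_\sigma^{T/\sigma}(\phi_\sigma,\lambda_\sigma)\Big|_{T=0}
\]
is entire. The sum is over the non-zero cones $\sigma$ such that $2h_\sigma$ is the neutral element of an $\mathfrak{sl}_2$-triple in the Levi subalgebra and no $t_u^\sigma$ vanishes identically.
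\end{theorem}

Here $Z_\sigma^{T/\sigma}$ is the regularized zeta function of $V_\sigma^0$, which is again of DK-type. It is a polynomial in a truncation parameter $T$. If $V_\sigma^0$ satisfies \eqref{eq: A}, it is the ordinary zeta function, and the summand is $Z_\sigma(\phi_\sigma,\lambda_\sigma)/\prod_ut_u^\sigma(\lambda)$. The full statement, Theorem \ref{thm: main}, applies to regularized zeta functions without assuming \eqref{eq: A}, so the formula can be iterated. A version with a sum over all cones holds for regular reductive PVSs in general (Proposition \ref{prop: regular}).

Our second result concerns $V=\Q^4\otimes\wedge^2\Q^5$, which comes from $E_8$. Let $f$ be its relative invariant of degree $40$ and let $X_0,X_1,X_2$ be the open real orbits. Taking $g^\lambda=\abs{\det(g|V)}^s$, we have
\begin{equation}\label{eq: xi}
Z(\phi_\infty\otimes\phi_{\fin},s)=\sum_i\xi_i(\phi_{\fin},s)\int_{X_i}\phi_\infty(v)\abs{f(v)}^{s-1}\,dv
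\end{equation}
with Dirichlet series $\xi_i$. For $\phi_{\fin}=\one_{V(\hat\Z)}$ they count quintic rings with a sextic resolvent by discriminant \cite{Bh1}.

\begin{theorem}\label{thm: quintic}
\leavevmode
\begin{enumerate}
\item The points which are poles of $Z(\phi,s)$ for some $\phi$ are exactly $\frac12\pm\frac1d$, $2\le d\le6$.
\item The points which are poles of some $\xi_i(\phi_{\fin},s)$ are exactly $1,\frac56,\frac34,\frac7{10},\frac23$.
\item For $\phi_{\fin}=\one_{V(\hat\Z)}$ the vector $(\xi_0,\xi_1,\xi_2)$ has poles at $1$, $\frac34$ and $\frac7{10}$, and a pole of order exactly four at $\frac23$.
\end{enumerate}
\end{theorem}

In particular, the candidate $\frac9{10}$ supplied by the $b$-function is not a pole. At $\frac56$ our proof uses congruence conditions, and we do not compute the exact orders of the poles other than $\frac12\pm\frac16$.

We never split the theta series into orbits. Instead we truncate the sum over all of $V(F)$ along the cones $\sigma$, and show by local invariance that the singular set does not affect the regularized integral. The truncation is modelled on Arthur's \cite{Ar1,Ar2} and on the regularized periods of \cite{JLR}. Versions for general cones are due to Zydor \cite{Zy} and to Asgari and Kaveh \cite{AK}. The closest earlier results on theta series are those of Levy \cite{Le}, who proved that their truncated integrals are asymptotic to exponential polynomials, and of Sakellaridis \cite{Sak}, who found their asymptotics along a fan and regularized their integrals away from critical exponents. What is needed here, in addition, is an exact formula which allows critical exponents, and the identification of its terms.

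Section \ref{sec: prelim} contains preliminaries and \S\ref{sec: statement} the precise statement. The truncated integral is studied for an arbitrary representation in \S\S\ref{sec: trunc}--\ref{sec: T}. We prove the principal part formula in \S\ref{sec: proof} and treat the quintic space in \S\ref{sec: quintic}.

\section{Preliminaries}\label{sec: prelim}

\subsection{Notation}
Let $G$ be a connected reductive group over a number field $F$ and let $V$ be an $F$-representation of $G$. We write $[G]=G(F)\bs G(\A)$ and $(g\phi)(v)=\phi(g^{-1}v)$. Fix a maximal split torus $T_0$, a minimal parabolic subgroup $P_0\supset T_0$ and a maximal compact subgroup $K\subset G(\A)$ in good position. Let $W$ be the Weyl group, $\aaa_0=X_*(T_0)\otimes\R$, and $H:G(\A)\to\aaa_0$ the Iwasawa projection. For $y\in\aaa_0$ let $e^y\in T_0(\R)^\circ$ satisfy $H(e^y)=y$.

We identify $\aaa_0$ with its dual by a rational $W$-invariant inner product. Thus $\aaa_G=X^*(G)\otimes\R\subset\aaa_0$, and $g^\lambda=e^{\sprod\lambda{H(g)}}$ for $\lambda\in\aaa_{G,\C}$. We give volume one to $K$, and to $N(F)\bs N(\A)$ for every unipotent group or vector space $N$.

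Sums over $\beta$ and $\alpha$ run over the weights of $T_0$ in $V$ and in $\g=\operatorname{Lie}G$ respectively, with multiplicities. For $x\in\aaa_0$ write $V=V_x^-\oplus V_x^0\oplus V_x^+$ according to the sign of $\sprod\beta x$, and put $V_x^\ge=V_x^0\oplus V_x^+$. The roots define a parabolic subgroup $P_x=M_xN_x$ in the same way. Set
\[
\delta_V=\sum_\beta\beta,\qquad
\delta_x=\sum_{\sprod\beta x>0}\beta-\sum_{\sprod\alpha x>0}\alpha,\qquad
\kappa(x)=\sprod{\delta_x}x.
\]
The function $\kappa$ is continuous, piecewise linear and $W$-invariant. If $x$ fixes a point with open orbit, then $V$ is an $x$-equivariant quotient of $\g$, and so
\begin{equation}\label{eq: kappaneg}
\kappa(x)\le0.
\end{equation}

Suppose that $V$ is a regular PVS with open orbit $X$ and set of fundamental characters $\fund$. Under \eqref{eq: A}, $\fund$ is a basis of $\aaa_G$, and by \cite[Theorem 4.3]{FL} the integral \eqref{eq: zeta} converges absolutely for $\Re\lambda\in\delta_V+\R_{>0}\fund$. (The variable in \cite{FL} is $\lambda-\delta_V$.) The next lemma is a variant of \cite[Lemma 5.6]{FL}.

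\begin{lemma}\label{lem: pos}
Let $V$ be regular and let $u\ne0$ be a rational point of $\aaa_0$ with $V_u^\ge\cap X\ne\emptyset$. Then $\kappa(u)\le\sprod{\delta_V}u$ and $\sprod\chi u\ge0$ for all $\chi\in\fund$. If \eqref{eq: A} holds and $u\perp\fund$, then $\kappa(u)<0$.
\end{lemma}

\begin{proof}
We may assume that $u$ is a cocharacter. Let $v\in V_u^\ge\cap X(F)$. The surjection $\g\to V$, $Y\mapsto Yv$ respects the decreasing filtrations defined by $u$. Hence for each $a$ there are at most as many $\beta$ with $\sprod\beta u<a$ as there are $\alpha$ with $\sprod\alpha u<a$. Integrating over $a<0$ gives the first inequality. The second holds because $v_0=\lim_{t\to0}u(t)v$ exists. If $u\perp\fund$ then $v_0\in X(F)$, and by \eqref{eq: A} $u$ is a non-central cocharacter of the reductive group $G_{v_0}^\circ$. Since $V\simeq\g/\g_{v_0}$, we get $\kappa(u)<0$.
\end{proof}

\subsection{}
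Return to an arbitrary $V$. Fix a rational simplicial fan $\Sigma$ whose support is the closed dominant chamber of $\aaa_0$, such that no weight of $V$ changes sign on a cone. Choose a rational generator of each ray and let $\Sigma_1$ be the set of these. We identify a cone with its set of generators, so that $\emptyset$ is the zero cone. We write $V_\sigma^0,P_\sigma,\delta_\sigma$, etc.\ for the objects attached to a point in the relative interior of $\sigma$, and $p_\sigma$ for the orthogonal projection onto the span of $\sigma$.

The split torus $S_\sigma$ generated by $\sigma$ is central in $M_\sigma$, and $G_\sigma=M_\sigma/S_\sigma$ acts on $V_\sigma^0$. We identify its space $\aaa_0$ with $\sigma^\perp$, and use a maximal compact subgroup containing the image of $K\cap M_\sigma(\A)$. The projections $\tau/\sigma$ of the cones $\tau\supset\sigma$, with generators $u-p_\sigma u$, form a fan for $(G_\sigma,V_\sigma^0)$. Write
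\[
dg=\delta_{P_\sigma}(m)^{-1}\,dn\,dm\,dk.
\]
We normalize the measure on $G_\sigma(\A)$ so that $dm$ is sent to the product measure by the map $[M_\sigma]\to\R^\sigma\times[G_\sigma]$ with first component $(\sprod u{H(m)})_{u\in\sigma}$. For $\phi\in\swrz(V(\A))$, $k\in K$ and $v\in V_\sigma^0(\A)$ put
\[
\phi_{\sigma,k}(v)=\int_{V_\sigma^+(\A)}\phi(k^{-1}(v+w))\,dw,\qquad\phi_\sigma=\int_K\phi_{\sigma,k}\,dk.
\]
For $\lambda\in\aaa_{G,\C}$ define $t_u^\sigma=t_u^\sigma(\lambda)\in\C$ and $\lambda_\sigma\in\aaa_{G_\sigma,\C}$ by
\begin{equation}\label{eq: tdef}
\delta_\sigma-\lambda=\sum_{u\in\sigma}t_u^\sigma u-\lambda_\sigma,\qquad\lambda_\sigma\perp\sigma.
\end{equation}
We extend $t^\sigma$ by zero to a vector in $\C^{\Sigma_1}$. The cone $\sigma$ is \emph{critical} at $\lambda$ if $t^\sigma=0$. Equivalently,
\[
\epsilon_u(\lambda):=\sprod\lambda u-\kappa(u)=0\quad\text{for all }u\in\sigma.
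\]

A truncation parameter is a vector $T\in\R^{\Sigma_1}$. Let $x_\sigma(T)$ be the point in the span of $\sigma$ with $\sprod u{x_\sigma(T)}=T_u$ for $u\in\sigma$. The numbers $T_u-\sprod u{x_\sigma(T)}$ define a truncation parameter $T/\sigma$ for $G_\sigma$. Note that $t^\sigma\cdot T=\sprod{\delta_\sigma-\lambda}{x_\sigma(T)}$. For $\tau\supset\sigma$ we have $x_\tau(T)=x_\sigma(T)+x_{\tau/\sigma}(T/\sigma)$ and $\delta_\tau=\delta_\sigma+\delta_{\tau/\sigma}$, whence
\begin{equation}\label{eq: trans}
t^\tau(\lambda)\cdot T=t^\sigma(\lambda)\cdot T+t^{\tau/\sigma}(\lambda_\sigma)\cdot(T/\sigma).
\end{equation}

\subsection{}
A \emph{graded pair} $(G',h)$ consists of a connected reductive $F$-group $G'$, with maximal split torus $T_0$, and an element $h\in X_*(T_0)\otimes\Q$. It defines the centralizer $G$ of $h$ and the space $V=\{v\in\g'\mid[h,v]=v\}$, which has finitely many geometric $G$-orbits \cite{Vi}. We take the inner product from a non-degenerate invariant form on $\g'$ which is rational and positive definite on the cocharacters of a maximal torus, for instance a trace form.

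We call $h$ \emph{Dynkin} if $2h$ is the neutral element of an $\mathfrak{sl}_2$-triple in $\g'$, possibly the zero triple. In this case $V$ is a regular PVS of DK-type \cite[\S3]{FL}. For any $h$ and any cone $\sigma$, the space $(G_\sigma,V_\sigma^0)$ comes from the graded pair
\[
G'_\sigma=Z_{G'}(S_\sigma)/S_\sigma,\qquad h_\sigma=h-p_\sigma h.
\]
Here we identify $\g'_\sigma$ with the orthogonal complement of $\sigma$ in its centralizer.

Let $e$ be a point of $V$ over an extension of $F$. By the graded Jacobson--Morozov theorem it lies in a triple $(e,2h_e,e^-)$ with $h_e\in\g$ and $[h,e^-]=-e^-$. Put
\[
z_e=h-h_e,\qquad\Nor_e=V/[\g,e].
\]
The element $z_e$ is familiar from the work of Vinberg and of Lusztig \cite{Lu} on graded Lie algebras.

\begin{lemma}\label{lem: ze}
\leavevmode
\begin{enumerate}
\item $z_e$ is a rational cocharacter of $G_e$ and $\sprod h{z_e}=\abs{z_e}^2$. Its weights are $\ge1$ on $\Nor_e$ and $\le0$ on $\g_e$.
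\item $z_e=0$ if and only if $h$ is Dynkin and $e\in X$.
\item If $h$ is Dynkin then $h\in\R_{>0}\fund$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $z_e$ centralizes the triple, so it is orthogonal to $h_e$. The space $\Nor_e$ is spanned by lowest weight vectors of the triple, and $\g_e$ by highest weight vectors. This proves (1). If $z_e=0$ then $h$ is Dynkin and $\Nor_e=0$. Conversely, if $h$ is Dynkin and $e\in X$, then $h\in[e,\g']$ is orthogonal to $\g_e$, so $z_e=0$.

The last remark also shows that $h=\sum a_i\chi_i$ with $\chi_i\in\fund$. Let $f_i$ be the corresponding invariants, and let $e$ be a smooth point of $f_i=0$ at which the other $f_j$ do not vanish. Then $\sprod{\chi_j}{z_e}=0$ for $j\ne i$. Since $df_i(e)$ is a non-zero form on $\Nor_e$, we have $\sprod{\chi_i}{z_e}\ge1$. As $a_i\sprod{\chi_i}{z_e}=\abs{z_e}^2>0$, we get $a_i>0$.
\end{proof}

Let $\pp$ be a finite place. A distribution $D$ on $V(F_\pp)$ has \emph{type} $\lambda$ if $D(g\phi)=g^\lambda D(\phi)$ for all $g\in G(F_\pp)$. The following is the usual uniqueness argument of the local theory (cf.\ \cite{Ig}).

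\begin{lemma}\label{lem: local}
The support of a non-zero distribution of type $\lambda$ contains a point $e$ such that
\begin{equation}\label{eq: local}
\sprod{\delta_V-\Re\lambda}z=\tr(z|\Nor_e)\quad\text{for every geometric cocharacter $z$ of $G_e$.}
\end{equation}
In particular, for fixed $\lambda_0$ and $\Re s\gg0$, no non-zero distribution of type $\lambda_0+sh$ is supported in $\{e\mid z_e\ne0\}$.
\end{lemma}

\begin{proof}
There are finitely many $G(F_\pp)$-orbits. An orbit $G(F_\pp)e$ which is open in the support carries a measure of type $\lambda$. Hence $g^\lambda=\abs{\det(g|[\g,e])}$ on $G_e(F_\pp)$. A real combination of $F_\pp$-rational characters of $G_e$ with trivial absolute value on $G_e(F_\pp)$ is trivial on $G_e^\circ$, which gives \eqref{eq: local}. For each orbit with $z_e\ne0$, the case $z=z_e$ of \eqref{eq: local} determines $\Re s$.
\end{proof}

\section{Statement of the principal part formula}\label{sec: statement}

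Let $V$ be any representation. For $\phi\in\swrz(V(\A))$ and $\sigma\in\Sigma$ the function
\[
\Theta_\sigma(g)=\sum_{v\in V_\sigma^0(F)}\int_{V_\sigma^+(\A)}\phi(g^{-1}(v+w))\,dw
\]
is left invariant under $M_\sigma(F)N_\sigma(\A)$. Define
\begin{equation}\label{eq: kernel}
k^T(g)=\sum_{\sigma\in\Sigma}(-1)^{\abs\sigma}\sum_{\gamma\in P_\sigma(F)\bs G(F)}\Theta_\sigma(\gamma g)\prod_{u\in\sigma}\one[\sprod u{H(\gamma g)}>T_u].
\end{equation}
The sum over $\gamma$ is finite, since the inequalities bound the height of $\gamma$ in the flag variety. We put $\partial_u=\partial/\partial T_u$ and $\partial_\sigma=\prod_{u\in\sigma}\partial_u$. A subscript $\sigma$ on $J$ or $Z$ refers to $(G_\sigma,V_\sigma^0)$.

\begin{proposition}\label{prop: J}
\leavevmode
\begin{enumerate}
\item The integral $J^T(\phi,\lambda)=\int_{[G]}k^T(g)g^{-\lambda}\,dg$ converges absolutely for all $T$ and $\lambda$. It is entire in $\lambda$ and continuous in $\phi$.
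\item As a function of $T$ it is a sum of exponentials $e^{t^\sigma\cdot T}$, $\sigma\in\Sigma$, multiplied by polynomials of degree at most $\dim\aaa_0$.
\item Let $Z^T(\phi,\lambda)$ be its purely polynomial part. If $t_u^\sigma\ne0$ for all $u\in\sigma$, put
\[
R_\sigma^T(\phi,\lambda)=e^{t^\sigma\cdot T}\prod_{u\in\sigma}(t_u^\sigma+\partial_u)^{-1}Z_\sigma^{T/\sigma}(\phi_\sigma,\lambda_\sigma),
\]
the inverses being taken on polynomials in $T$. Then, summing over these cones,
\begin{equation}\label{eq: master}
J^T(\phi,\lambda)=Z^T(\phi,\lambda)+\sum_{\sigma\ne\emptyset}R_\sigma^T(\phi,\lambda).
\end{equation}
\end{enumerate}
\end{proposition}

Let $\Aff$ be an affine subspace of $\aaa_{G,\C}$. Remove from it the zero sets of those $t_u^\sigma$ which do not vanish identically on $\Aff$, and call the rest $\Aff^\circ$. On $\Aff^\circ$ the sum in \eqref{eq: master} is over a fixed set $\Sigma(\Aff)$ of non-zero cones. By \eqref{eq: trans}, \eqref{eq: master} and induction on $\dim\aaa_0$, the function $Z^T(\phi,\cdot)$ is holomorphic on $\Aff^\circ$ and extends meromorphically to $\Aff$. This extension is the \emph{regularized zeta function} on $\Aff$.

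\begin{theorem}\label{thm: main}
Suppose that $V$ comes from a graded pair $(G',h)$ and that $\Aff+\C h=\Aff$. Let $\phi\in\swrz(V(\A))$.
\begin{enumerate}
\item If $h$ is not Dynkin, the regularized zeta function vanishes identically on $\Aff$.
\item If $h$ is Dynkin and \eqref{eq: A} holds, it is the meromorphic continuation to $\Aff$ of the integral \eqref{eq: zeta}.
\item In all cases,
\[
Z^T(\phi,\lambda)+\sum_{\sigma\in\Sigma(\Aff):\ h_\sigma\text{ Dynkin}}R_\sigma^T(\phi,\lambda)
\]
is entire on $\Aff$, and equal to $J^T(\phi,\lambda)$. It remains holomorphic at a given $\lambda_0\in\Aff$ if we keep only the cones which are critical at $\lambda_0$.
\item $Z^T(\phi,\lambda)=Z^T_{V^*}(\hat\phi,\lambda-\delta_V)$.
\end{enumerate}
\end{theorem}

Theorem \ref{thm: intro} is the case $\Aff=\aaa_{G,\C}$, $T=0$. Part (3) should be compared with \cite[Theorem 8.3]{FL}.

\begin{example}
For binary cubic forms we have $G=\GL_2$, with weights $(2,-1)$, $(1,0)$, $(0,1)$, $(-1,2)$. The rays are generated by
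\[
(1,1),\quad(2,1),\quad(1,0),\quad(0,-1),\quad(-1,-2),\quad(-1,-1).
\]
They are critical at $s\delta_V$ for $s=1,\frac56,1,0,\frac16,0$ respectively. Adjacent rays give different values, so the poles are simple. The six contributions to the residues are multiples of $\hat\phi(0)$, of Tate integrals at $\frac13,2,-1,\frac23$, and of $\phi(0)$. This is the shape of the formula of Shintani and Wright \cite{Sh1,Wr}.
\end{example}

\section{Truncating the theta function}\label{sec: trunc}

In this section we prove part (1) of Proposition \ref{prop: J}. Identities between functions of $H$ or $g$ are meant almost everywhere.

\subsection{}
Let $\sigma\subset\tau$ and $H\in\aaa_0$, and write
\begin{equation}\label{eq: y}
y=p_\tau H-x_\tau(T)=\sum_{u\in\tau}y_uu.
\end{equation}
Put
\[
\one_\sigma^\tau(H)=\prod_{u\in\tau\setminus\sigma}\one[y_u>0],\qquad
\hat\one_\sigma^\tau(H)=\prod_{u\in\tau\setminus\sigma}\one[\sprod u{y-p_\sigma y}>0].
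\]
Thus $\hat\one_\emptyset^\tau$ is the cut-off in \eqref{eq: kernel}, and $\hat\one_\sigma^\tau$ is the cut-off for $G_\sigma$ and $T/\sigma$. Langlands's combinatorial lemma takes the following form.

\begin{lemma}\label{lem: langlands}
If $\sigma\subsetneq\tau$ then $\sum_{\sigma\subset\omega\subset\tau}(-1)^{\abs\omega}\one_\sigma^\omega\hat\one_\omega^\tau=0$.
\end{lemma}

\begin{proof}
Projecting to $\sigma^\perp$, we may assume that $\sigma=\emptyset$. For $u\notin\omega$, the $u$-coordinate of $p_{\omega\cup\{u\}}y$ has the sign of $\sprod u{y-p_\omega y}$. On the wall where these vanish we have $p_{\omega\cup\{u\}}y=p_\omega y$, so the remaining conditions for $\omega$ and $\omega\cup\{u\}$ agree there. Hence the jumps cancel in pairs and the sum is constant. If $\sprod uy<0$ for all $u$, every term vanishes. For $\omega\ne\emptyset$ this is because $\sprod y{p_\omega y}\ge0$.
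\end{proof}

Define
\[
k_\sigma^T(g)=\sum_{\tau\supset\sigma}(-1)^{\abs{\tau\setminus\sigma}}\sum_{\gamma\in P_\tau(F)\bs P_\sigma(F)}\hat\one_\sigma^\tau(H(\gamma g))\Theta_\tau(\gamma g),
\]
and define $F_\sigma^T$ in the same way with every $\Theta_\tau$ replaced by $1$. Lemma \ref{lem: langlands} gives
\begin{align}
\Theta_\sigma(g)&=\sum_{\tau\supset\sigma}\ \sum_{\gamma\in P_\tau(F)\bs P_\sigma(F)}\one_\sigma^\tau(H(\gamma g))k_\tau^T(\gamma g),\label{eq: inv}\\
1&=\sum_{\tau\supset\sigma}\ \sum_{\gamma\in P_\tau(F)\bs P_\sigma(F)}\one_\sigma^\tau(H(\gamma g))F_\tau^T(\gamma g).\label{eq: partition}
\end{align}
These sums are finite as well. Indeed, $\one_\sigma^\tau$ forces $y-p_\sigma y$ to be dominant for $M_\sigma$, which again bounds the height of $\gamma$.

\begin{lemma}\label{lem: compact}
The function $F_\emptyset^T$ on $[G]$ is bounded and compactly supported, locally uniformly in $T$.
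\end{lemma}

\begin{proof}
First let $\Phi$ be a complete simplicial fan in a Euclidean space. We claim that
\begin{equation}\label{eq: toric}
\sum_{\sigma\in\Phi}(-1)^{\abs\sigma}\prod_{u\in\sigma}\one[\sprod uH>T_u]
\end{equation}
has bounded support, locally uniformly in $T$. For $T=0$ and $H\ne0$ the sum vanishes, because the subcomplex spanned by the vertices in an open hemisphere is a deformation retract of the hemisphere. Changing one coordinate $T_u$ changes the sum only where $\sprod uH$ is bounded. There the change is, up to sign, the corresponding sum for the fan $\Phi/u$ with bounded parameters. The claim follows by induction on the dimension.

Now use Arthur's partition \cite[Lemma 6.4]{Ar1}. For a fixed sufficiently regular $T_1\in\aaa_0$ and every standard parabolic subgroup $P$,
\[
\sum_{Q\subset P}\ \sum_{\gamma\in Q(F)\bs P(F)}F^Q(\gamma g,T_1)\prod_{\alpha\in\Delta_Q^P}\one[\sprod\alpha{H(\gamma g)-T_1}>0]=1.
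\]
Here $\Delta_Q^P$ is the set of simple roots of $Q\cap M_P$ on $\aaa_Q$, and $F^Q(\cdot,T_1)$ is the characteristic function of a set which is relatively compact modulo $Q(F)N_Q(\A)e^{\aaa_Q}$. Inserting this with $P=P_\sigma$ gives
\[
F_\emptyset^T(g)=\sum_Q\ \sum_{\gamma\in Q(F)\bs G(F)}F^Q(\gamma g,T_1)\Gamma_Q(H(\gamma g)),
\]
where
\[
\Gamma_Q(H)=\sum_{\sigma\subset\aaa_Q}(-1)^{\abs\sigma}\hat\one_\emptyset^\sigma(H)\prod_{\alpha\in\Delta_Q^G,\ \alpha\perp\sigma}\big(1-\one[\sprod{-\alpha}{H-T_1}>0]\big).
\]
The sets $\sigma\cup(-I)$, with $\sigma\subset\aaa_Q$ and $I\subset\Delta_Q^G$ orthogonal to $\sigma$, form a complete simplicial fan in $\aaa_Q$. One sees this by projecting a point to the nearest point of the closed chamber. Thus $\Gamma_Q$ is of the form \eqref{eq: toric}. Hence $F^Q\Gamma_Q$ is bounded and compactly supported on $Q(F)\bs G(\A)$, and the lemma follows.
\end{proof}

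\subsection{}
We turn to the convergence of $J^T$. Inserting \eqref{eq: partition} in \eqref{eq: kernel}, we get
\[
k^T(g)=\sum_\tau\ \sum_{\gamma\in P_\tau(F)\bs G(F)}F_\tau^T(\gamma g)E_\tau(\gamma g),\qquad
E_\tau=\sum_{\sigma\subset\tau}(-1)^{\abs\sigma}\hat\one_\emptyset^\sigma\one_\sigma^\tau\Theta_\sigma.
\]
By Lemma \ref{lem: compact} for $G_\tau$, the function $F_\tau^T$ is bounded. Modulo $P_\tau(F)$, its support consists of elements $g=ne^yc$, where $y$ is given by \eqref{eq: y} with $H=H(g)$, and $n\in N_\tau(\A)$ and $c\in G(\A)$ lie in fixed compact sets. Both the measure and $g^{-\lambda}$ grow at most exponentially in $\abs y$. It therefore suffices to show that for every $N$
\begin{equation}\label{eq: decay}
\abs{E_\tau(g)}\le\nu_N(\phi)e^{-N\abs y}
\end{equation}
with a continuous seminorm $\nu_N$.

Let $A=\{u\in\tau\mid y_u>0\}$ and $B=\{u\in\tau\mid\sprod uy>0\}$. The cones contributing to $E_\tau$ are those with $\tau\setminus A\subset\sigma\subset B$. We may thus assume that $A\cup B=\tau$ and $y\ne0$. Then
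\[
\abs y^2=\sum_{u\in\tau}y_u\sprod uy\le\sum_{u\in A\cap B}y_u\sprod uy,
\]
so some $u_0\in A\cap B$ satisfies $y_{u_0}\gg\abs y$. We pair each contributing $\sigma\not\ni u_0$ with $\sigma'=\sigma\cup\{u_0\}$ and estimate $\Theta_\sigma(g)-\Theta_{\sigma'}(g)$.

Both functions are left $N_\sigma(\A)$-invariant, so we may take $n\in(N_\tau\cap M_\sigma)(\A)$. The vector $y'=\sum_{u\in\tau\setminus\sigma}y_uu$ lies in the cone $\tau$, and $e^{y-y'}$ is central in $M_\sigma$. Hence $e^{-y}ne^y$ is bounded. Replacing $\phi$ by a translate from a bounded family, we may assume that $g=e^y$.

On a weight $\beta$ of $V_\sigma^0$ we have $\sprod\beta y=\sprod\beta{y'}$. Since $\beta$ does not change sign on $\tau$, we get $\pm\sprod\beta y\gg\abs y$ whenever $\pm\sprod\beta{u_0}>0$. Write $V_\sigma^0=U^-\oplus V_{\sigma'}^0\oplus U^+$ according to the sign at $u_0$. The terms of $\Theta_\sigma(e^y)$ with non-zero component in $U^-$ contribute $O(e^{-N\abs y})$. To the others we apply Poisson summation in $U^+$. The non-zero frequencies contribute $O(e^{-N\abs y})$, and the zero frequency gives $\Theta_{\sigma'}(e^y)$. This proves \eqref{eq: decay}, locally uniformly in $T$. \qed

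\section{Dependence on the truncation parameter}\label{sec: T}

\subsection{}
For each $u\in\Sigma_1$ let $c_u$ be a continuous real function on $P_u(\A)\bs G(\A)$. Define $J^{T+c}$ by replacing $T_u$ with $T_u+c_u(\gamma g)$ in \eqref{eq: kernel}.

\begin{lemma}\label{lem: shift}
We have
\[
J^{T+c}(\phi,\lambda)=\sum_{\tau\in\Sigma}\int_K\int_0^{c(k)}e^{t^\tau\cdot(T+z)}J_\tau^{(T+z)/\tau}(\phi_{\tau,k},\lambda_\tau)\,dz\,dk.
\]
Here $z\in\R^\tau\subset\R^{\Sigma_1}$, and each $z_u$ is integrated from $0$ to $c_u(k)$.
\end{lemma}

\begin{proof}
Write $\one[\sprod uH>T_u+c_u]=\one[\sprod uH>T_u]-I_u$, where $I_u$ is the oriented characteristic function of the interval from $T_u$ to $T_u+c_u$. Expand the products and collect the terms containing exactly the $I_u$ with $u\in\tau$. They give the sum over $P_\tau(F)\bs G(F)$ of $k_\tau^{T+z}\prod_{u\in\tau}I_u$, where $z_u=\sprod uH-T_u$ for $u\in\tau$. Now $k_\tau^{T+z}(nmk)$ equals $\abs{\det(m|V_\tau^+)}$ times the kernel \eqref{eq: kernel} for $G_\tau$, $\phi_{\tau,k}$ and $(T+z)/\tau$. The lemma follows from the Iwasawa decomposition and \eqref{eq: tdef}. All integrals converge absolutely by \S\ref{sec: trunc}.
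\end{proof}

Taking $c$ constant, we see by induction that $J^T$ is smooth in $T$ and that
\begin{equation}\label{eq: deriv}
\partial_\tau J^T(\phi,\lambda)=e^{t^\tau\cdot T}J_\tau^{T/\tau}(\phi_\tau,\lambda_\tau),\qquad\tau\in\Sigma.
\end{equation}
Moreover $\partial_\tau J^T=0$ for any subset $\tau\subset\Sigma_1$ which is not a cone.

\begin{proof}[Proof of Proposition \ref{prop: J}, parts (2) and (3)]
By induction on $\dim\aaa_0$, \eqref{eq: deriv} and \eqref{eq: trans}, the first derivatives of $J^T$ are exponential polynomials with exponents among the $t^\sigma$ and degrees less than $\dim\aaa_0$. This gives (2).

Write $J^T=\sum_te^{t\cdot T}q_t(T)$. Let $t=t^\tau$ be an exponent and let $\sigma\subset\tau$ be its support. Since $\delta_\tau-\delta_\sigma\perp\sigma$, equation \eqref{eq: tdef} shows that $t=t^\sigma$. The exponents are therefore indexed, without repetition, by the cones $\sigma$ with all $t_u^\sigma\ne0$. Comparing the coefficients of $e^{t\cdot T}$ in \eqref{eq: deriv} for $\sigma$, we find
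\[
\prod_{u\in\sigma}(t_u+\partial_u)\,q_t=Z_\sigma^{T/\sigma}(\phi_\sigma,\lambda_\sigma).\qedhere
\]
\end{proof}

Next let $a\in G(\A)$ and take $c_u(g)=\sprod u{H(g)-H(ga^{-1})}$. Then $J^{T+c}(\phi,\lambda)=a^{-\lambda}J^T(a\phi,\lambda)$. By \eqref{eq: trans}, the exponents of the term $\tau$ in Lemma \ref{lem: shift} are among the $t^\sigma$ with $\sigma\supset\tau$. None of them is zero unless $\tau$ is critical. Taking polynomial parts gives
\begin{equation}\label{eq: variance}
a^{-\lambda}Z^T(a\phi,\lambda)-Z^T(\phi,\lambda)=\sum_{\tau\ne\emptyset\text{ critical}}\int_K\int_0^{c(k)}Z_\tau^{(T+z)/\tau}(\phi_{\tau,k},\lambda_\tau)\,dz\,dk.
\end{equation}

\subsection{}
Call $u\in\Sigma_1$ \emph{active} for $\phi$ if $\phi$ does not vanish identically on $G(\A)V_u^\ge(\A)$. A cone is active if all its generators are. If $\tau$ is not active, then $\Theta_\tau$, $k_\tau^T$ and $\phi_\tau$ vanish. Let $\gamma_\tau=\det(\sprod u{u'})_{u,u'\in\tau}$.

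\begin{lemma}\label{lem: crude}
If no active generator is critical at $\lambda$, then $Z^T(\phi,\lambda)$ is independent of $T$, and
\begin{equation}\label{eq: crude}
Z^T(\phi,\lambda)=\sum_{\tau\text{ active}}\frac{\gamma_\tau\,\partial_\tau J^T(\phi,\lambda)}{\prod_{u\in\tau}\epsilon_u(\lambda)}.
\end{equation}
\end{lemma}

\begin{proof}
Adding $r(\sprod u{u'})_{u'}$ to $T$ leaves $T/u$ unchanged. By \eqref{eq: deriv} it multiplies $\partial_uJ^T$ by $e^{-r\epsilon_u}$. Therefore
\[
\epsilon_u\partial_uJ^T+\sum_{u'}\sprod u{u'}\partial_u\partial_{u'}J^T=0,
\]
and only active generators contribute. In other words, the matrix of commuting operators $L=\operatorname{diag}(\epsilon_u)+(\sprod u{u'}\partial_u)$, indexed by the active generators, annihilates the gradient of $J^T$. By Cramer's rule $(\det L)J^T$ is constant. The right-hand side of \eqref{eq: crude} is $(\det L)J^T/\prod_u\epsilon_u$. Being constant, it equals its polynomial part, to which only $\tau=\emptyset$ contributes.
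\end{proof}

\begin{corollary}\label{cor: leading}
Let $\lambda,\nu\in\aaa_{G,\C}$, and suppose that $\sprod\nu u\ne0$ for every active generator $u$ critical at $\lambda$. Let $k$ be the largest dimension of an active cone critical at $\lambda$. Then
\[
\lim_{s\to0}s^kZ^T(\phi,\lambda+s\nu)=\sum_\tau\frac{\gamma_\tau Z_\tau^{T/\tau}(\phi_\tau,\lambda_\tau)}{\prod_{u\in\tau}\sprod\nu u},
\]
summed over such cones of dimension $k$. Each $Z_\tau^{T/\tau}(\phi_\tau,\cdot)$ is holomorphic and independent of $T$ near $\lambda_\tau$.
\end{corollary}

\begin{proof}
Let $\tau$ be one of these cones and $\sigma\supset\tau$. We have $\gamma_\sigma=\gamma_\tau\gamma_{\sigma/\tau}$. Since $\tau$ is critical, the numbers $\epsilon_u(\lambda)$ for $u\in\sigma\setminus\tau$ are those attached to $G_\tau$ and $\lambda_\tau$. They are non-zero for active $\sigma$, by the maximality of $k$. Now apply Lemma \ref{lem: crude} to $G$ and to $G_\tau$, and use \eqref{eq: deriv}.
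\end{proof}

\begin{proposition}\label{prop: regular}
Let $V$ be any regular PVS satisfying \eqref{eq: A}. Suppose that $\phi$ is a pure tensor one of whose local factors vanishes outside $X$. Then $Z(\phi,\lambda)=Z^T(\phi,\lambda)$ for $\Re\lambda\in\delta_V+\R_{>0}\fund$. Hence \eqref{eq: master} gives all principal parts of $Z(\phi,\cdot)$.
\end{proposition}

\begin{proof}
We have $Z(\phi,\lambda)=\int_{[G]}\Theta_\emptyset(g)g^{-\lambda}\,dg$. If $u$ is active then $V_u^\ge$ meets $X$, so $\Re\epsilon_u>0$ by Lemma \ref{lem: pos}. Integrate \eqref{eq: inv} for $\sigma=\emptyset$ as in the proof of Lemma \ref{lem: shift}. The term $\tau$ converges absolutely to
\[
\gamma_\tau e^{t^\tau\cdot T}J_\tau^{T/\tau}(\phi_\tau,\lambda_\tau)\prod_{u\in\tau}\int_0^\infty e^{-\epsilon_uy_u}\,dy_u.
\]
The sum of these terms is \eqref{eq: crude}.
\end{proof}

\begin{remark}
Such test functions suffice to recover the Dirichlet series of $V$. If $u$ is active and critical at the rightmost point $\lambda=\delta_V$, then equality holds in the first inequality of Lemma \ref{lem: pos}. Its proof then gives $\dim V/V_u^\ge=\dim G/P_u$. Thus $V_u^\ge$ is special in the sense of \cite[Definition 6.5]{FL}.
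\end{remark}

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

Fix a finite place $\pp$. By analytic continuation along lines, it is enough to prove (1) and (2) at $\lambda=\lambda_0+sh$ for arbitrary fixed $\lambda_0$ and $\Re s\gg0$. A cone $\tau$ which is critical at such a point is orthogonal to $h$. For it we have $h_\tau=h$ and $\lambda_\tau=(\lambda_0)_\tau+sh$.

We prove (1) by induction on $\dim\aaa_0$. If $\tau\ne\emptyset$ is critical, then $h_\tau$ is not Dynkin, since a triple in $\g'_\tau$ is also one in $\g'$. So the right-hand side of \eqref{eq: variance} vanishes by the induction hypothesis. Fixing the factor of $\phi$ away from $\pp$, we obtain from $Z^T(\cdot,\lambda)$ a distribution of type $\lambda$ on $V(F_\pp)$. By Lemma \ref{lem: ze} we have $z_e\ne0$ for every $e$. The distribution is therefore zero by Lemma \ref{lem: local}.

For (2), let again $\tau\ne\emptyset$ be critical. If $h_\tau$ were Dynkin, then $V_\tau^0$ would meet $X$. Any $u\in\tau$ would then be orthogonal to $\fund$, and Lemma \ref{lem: pos} would give $\kappa(u)<0=\sprod\lambda u$, a contradiction. Thus (1) and \eqref{eq: variance} show that $Z^T(\cdot,\lambda)$ has type $\lambda$ at $\pp$. By Lemma \ref{lem: ze}(3) the integral $Z(\cdot,\lambda)$ converges, and it has the same type. By Proposition \ref{prop: regular} the difference is supported outside $X(F_\pp)$. It vanishes by Lemmas \ref{lem: ze} and \ref{lem: local}.

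The image of $\Aff$ under $\lambda\mapsto\lambda_\sigma$ is stable under translation by $\C h_\sigma$. Hence (1) removes from \eqref{eq: master} all cones for which $h_\sigma$ is not Dynkin. This is the first assertion of (3).

For the second, choose $\xi\in\R^{\Sigma_1}$ such that $t^\sigma(\lambda_0)\cdot\xi\ne0$ whenever $\sigma$ is not critical at $\lambda_0$. Let $q_1(Y)$ and $q_2(Y)$ be the products of $(Y-t^\sigma(\lambda)\cdot\xi)^{1+\dim\aaa_0}$ over the cones which are, respectively are not, critical at $\lambda_0$. For $\lambda$ near $\lambda_0$ they are coprime. So $r_1q_1+r_2q_2=1$ for polynomials $r_i$ with coefficients holomorphic in $\lambda$. The operator $(r_2q_2)(\partial_\xi)$ fixes $Z^T$ and the critical terms and annihilates the others. Applied to $J^T$, it gives a function holomorphic at $\lambda_0$.

Finally, $\Sigma$ is also a fan for $V^*$. By Poisson summation, $\Theta_\sigma(g)$ is $g^{\delta_V}$ times the corresponding function for $V^*$ and $\hat\phi$. This proves (4). \qed

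\section{The quintic space}\label{sec: quintic}

\subsection{}
Let $F=\Q$, let $G'$ be split of type $E_8$, and let $2h$ belong to the orbit $E_8(a_7)$. Then $G$ is the image of $\GL_4\times\GL_5$ acting on $V=\Q^4\otimes\wedge^2\Q^5$. The generic stabilizer is finite and $f$ has character $\delta_V$. We take the standard $K$ and write $Z(\phi,s)$ for $Z(\phi,s\delta_V)$. Identifying $V^*$ with $V$ by the standard basis, Theorem \ref{thm: main} gives $Z(\phi,s)=Z(\hat\phi,1-s)$.

We use two facts from the literature. The first is the $b$-function, found by Ozeki and Yano (see \cite{Oz} and \cite[Appendix, no.~11]{Ki}). Up to a constant, $f(\partial)f^{s+1}=b(s)f^s$ with
\begin{equation}\label{eq: b}
b(s-1)=s^8\big[(s^2-\tfrac19)(s^2-\tfrac1{16})(s^2-\tfrac1{36})\big]^4\big[(s^2-\tfrac1{100})(s^2-\tfrac9{100})\big]^2.
\end{equation}
In particular, the integrals in \eqref{eq: xi} converge for $\Re s>\frac13$.

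The second is the list of distinguished nilpotent orbits of Dynkin index $I<40$ in simply laced simple Lie algebras \cite{Dy,CM}. With roots of square length $2$, the index is $I=2\abs{h_e}^2$.
\begin{equation}\label{eq: list}
\begin{array}{c|ccccccccccc}
&A_1&A_2&A_3&A_4&A_5&D_4(a_1)&D_4&D_5(a_1)&D_6(a_2)&E_6(a_3)&E_7(a_5)\\\hline
I&1&4&10&20&35&12&28&30&38&36&39
\end{array}
\end{equation}

Write cocharacters as $(x_1,\dots,x_4;x'_1,\dots,x'_5)$ and characters in the dual coordinates. The weights of $V$ are $[i;jk]=x_i+x'_j+x'_k$. We have $\delta_V=(10^4;16^5)=2h$ and $\abs h^2=20$. With $n=\sum x_i$ and $n'=\sum x'_j$, the square length of a cocharacter is $\sum x_i^2+\sum{x'_j}^2+(n+n')(n+3n')$. Put
\[
\Delta(x)=\kappa(x)-\tfrac12\sprod{\delta_V}x=\tfrac12\sum_\beta\abs{\sprod\beta x}-\tfrac12\sum_\alpha\abs{\sprod\alpha x}.
\]
A generator $u$ is critical at $s\delta_V$ if and only if
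\begin{equation}\label{eq: crit}
\Delta(u)=(s-\tfrac12)\sprod{\delta_V}u.
\end{equation}

Consider the following cocharacters.
\[
\begin{array}{c|c|c|c}
d&\varpi_d&\delta_{\varpi_d}&\dim V^0_{\varpi_d}\\\hline
2&(0,-1,-1,-1;1,1,0,0,0)&(4,2,2,2;4,4,4,4,4)&21\\
3&(1,0,-1,-1;1,1,0,0,-1)&(5,4,3,3;6,6,6,6,6)&13\\
4&(1,0,-1,-2;2,1,0,0,-1)&(5,5,4,4;8,7,7,7,7)&9\\
5&(2,1,0,-1;2,1,0,-1,-2)&(5,5,5,5;9,8,8,8,7)&7\\
6&(3,1,0,-1;2,1,0,-1,-2)&(6,5,5,5;9,8,9,8,8)&7
\end{array}
\]
One checks that
\[
\abs{\varpi_d}^2=\sprod{\delta_V}{\varpi_d}=d(d-1),\qquad\Delta(\varpi_d)=d-1,\qquad\dim V_{\varpi_d}^0=\dim M_{\varpi_d}-1.
\]
Choose $P_0$ so that all $u_d=-\varpi_d$ are dominant, and let $u=u_d$. By the last equality, $G_u$ has finite generic stabilizer on $V_u^0$. Hence the weights of $V_u^0$ span $u^\perp$, so $u$ spans a ray of $\Sigma$, and we take it as the generator. By Lemma \ref{lem: ze}, $h_u$ is Dynkin. For $e$ in the open orbit $X_d^0$ of $V_u^0$ we may take $h_e=h_u$ and $z_e=\varpi_d/2$.

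Let $O_d=Ge$. The representation theory of $\mathfrak{sl}_2$ gives
\begin{equation}\label{eq: stratum}
P_ue=X_d^0+V_u^+,\qquad\{g\in G\mid ge\in V_u^\ge\}=P_u.
\end{equation}
Indeed, $\operatorname{ad}e$ maps $\operatorname{Lie}N_u$ onto $V_u^+$. Moreover, $V_u^\ge$ lies in the second step of the Jacobson--Morozov filtration of $e$, whose stabilizer in $G$ is $P_u$, so the second equality follows from \cite[Theorem 3.1]{FL}.

\subsection{}
The next lemma isolates the rays $u_d$. The inequality for the length in its proof is an instance of Kempf's optimality theory \cite{Ke}.

\begin{lemma}\label{lem: extremal}
\leavevmode
\begin{enumerate}
\item $\Delta(x)>0$ for $x\ne0$.
\item If $\sprod{\delta_V}x=-1$ then $\Delta(x)\ge\frac16$.
\item If in addition $V_x^\ge$ meets $O_d$, then $\Delta(x)\ge\frac1d$, with equality only for the $W$-conjugates of $\bar u_d=u_d/(d(d-1))$.
\end{enumerate}
\end{lemma}

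\begin{proof}
Let $\phi$ be the Gaussian on $V(\R)$. Since $\abs f^{-1}dv$ is the invariant measure on $X(\R)$,
\[
\int_{G(\R)}\abs{\det(g|V)}^{-1/2}\int_{V(\R)}\phi(g^{-1}v)\phi(v)\,dv\,dg\ll\Big(\int\phi\,\abs f^{-1/2}dv\Big)^2<\infty.
\]
The integrand at $g\in Ke^xK$ is $\prod_\beta(2\cosh\sprod\beta x)^{-1/2}$. By the Cartan integration formula, $e^{-\Delta}$ is integrable on a translate of the dominant chamber. As $\Delta$ is homogeneous and Lipschitz, (1) follows.

Let $O$ be $\{0\}$ or one of the $O_d$. Let $C$ be the set of $x$ with $\sprod{\delta_V}x=-1$ and $O\subset GV_x^\ge$. It is closed and $W$-stable, and by (1) $\Delta$ attains its minimum on a compact subset of $C$. Let $x$ be a minimum point of greatest length. We claim that $x$ is conjugate to one of $\bar u_2,\dots,\bar u_6$.

Choose $v$ in the open $M_x$-orbit of $V_x^0$ over $\bar\Q$, so that a maximal torus $S$ of its stabilizer in $M_x$ lies in $T_0$. Then $x\in X_*(S)\otimes\R$. If $\dim S>1$, this space contains some $y\ne0$ with $\sprod{\delta_V}y=0$. For small $y$ we have $V_{x\pm y}^\ge\supset v+V_x^+$. The sets $GV_{x\pm y}^\ge$ are closed, so they contain $GV_x^\ge$. Thus $x\pm y\in C$. By \eqref{eq: kappaneg} for $(M_x,V_x^0)$ we have $\Delta(x+y)+\Delta(x-y)\le2\Delta(x)$. So $x\pm y$ are both minimum points, and one of them is longer than $x$. This contradiction shows that $\dim S=1$.

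Choose the triple of $v$ in the Levi subgroup $L=Z_{G'}(x)$. Then $z_v\in\R x$, and $z_v\ne0$ because $\sprod hx\ne0$. The centralizer of the triple in $L$ commutes with $h$, so it has rank one. Hence $L$ is a maximal Levi subgroup and $v$ is distinguished in it, with index $I=40-2\abs{z_v}^2<40$. By \eqref{eq: list} the possibilities are
\[
E_7(a_5),\quad E_6(a_3)+A_1,\quad D_5(a_1)+A_2,\quad A_4+A_3,\quad A_4+A_2+A_1.
\]
In each case $z_v$ is conjugate in $E_8$ to a positive multiple of a definite fundamental coweight, and the multiple is determined by $I$. So the pair $(h,z_v)$ is determined up to the Weyl group of $E_8$. Therefore $x$ is determined up to the stabilizer $W$ of $h$. There are thus at most five classes of points with $\sprod{\delta_V}x=-1$ and $\dim S=1$. The five points $\bar u_d$ have this property and have different lengths. This proves the claim. Since $\Delta(\bar u_d)=1/d$, part (2) follows.

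Let now $O=O_d$ and let $x\in C$ be arbitrary. By the Bruhat decomposition and \eqref{eq: stratum}, after conjugating $x$ by $W$ the space $V_x^\ge$ meets $X_d^0+V_{u_d}^+$. Being $T_0$-stable, it meets $X_d^0$. The fundamental characters of $V_{u_d}^0$ are therefore non-negative on $x$, and so is $h_{u_d}=h-\varpi_d/2$ by Lemma \ref{lem: ze}(3). Consequently
\[
1=-2\sprod hx\le\sprod{u_d}x\le\abs{u_d}\abs x.
\]
That is, $\abs x\ge\abs{\bar u_d}$, with equality only if $x=\bar u_d$. If $\bar u_{d'}$ is a longest minimum point, we get $d'\le d$ from its length and $d'\ge d$ from $\bar u_d\in C$. So $d'=d$. Every minimum point then has length $\abs{\bar u_d}$, and (3) follows.
\end{proof}

\subsection{}\label{sec: noother}
We show that there are no poles other than those listed in Theorem \ref{thm: quintic}. By Lemma \ref{lem: extremal}(1), \eqref{eq: crit} and \eqref{eq: crude}, all poles of $Z(\phi,s)$ are real. If a local factor of $\phi$ vanishes outside $X$, the active generators satisfy $\sprod{\delta_V}u\ge0$, and there is no pole with $s\le\frac12$.

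As in \cite{SS}, take $\phi_\infty=f(\partial)\psi$ with $\psi\in C_c^\infty(X_i)$. The last remark applies to $\phi$ and to $\hat\phi$, so $Z(\phi,s)$ is entire. Integration by parts shows that
\begin{equation}\label{eq: bxi}
b(s-2)\,\xi_i(\phi_{\fin},s)\text{ is entire.}
\end{equation}
The series converge for $\Re s>1$, so their poles are among $1,\frac9{10},\frac56,\frac34,\frac7{10},\frac23$. By \eqref{eq: xi} and the functional equation, it remains to show that $Z(\phi,s)$ is holomorphic at $\frac1{10}$ for all $\phi$.

Suppose not. At a prime $p$, the leading Laurent coefficient gives a non-zero distribution of type $\frac1{10}\delta_V$ supported outside $X$. By Lemma \ref{lem: local} there is $e\notin X$ such that
\begin{equation}\label{eq: nine}
\tfrac95\sprod hz=\tr(z|\Nor_e)\quad\text{for all cocharacters $z$ of $G_e$.}
\end{equation}
Take a maximal torus of the centralizer in $G'$ of the triple of $e$ which contains $z_e$. It lies in $G_e$, and we may conjugate it into $T_0$. Let $Y$ be its cocharacter lattice and $L$ its centralizer in $G'$. Then $e$ is distinguished in $L$, of index $I=40-2\abs{z_e}^2<40$.

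By Lemma \ref{lem: ze}(1) we have $\tr(z_e|\Nor_e)=\kappa(z_e)$. Thus \eqref{eq: nine} implies
\begin{equation}\label{eq: nine2}
z_e\in5Y^*,\qquad\kappa(z_e)=\tfrac9{10}\sprod{\delta_V}{z_e},
\end{equation}
where $Y^*$ is the dual lattice. The discriminant of $Y$ equals that of the root lattice of $L$. It is prime to $5$ unless $L$ has a factor $A_4$, in which case it is exactly divisible by $5$.

If there is no such factor, then $25$ divides $40-I$, so $I=15$. By \eqref{eq: list} the Levi subgroup is $A_3+A_2+A_1$. It lies in $E_7$, and $Y$ has an orthogonal basis consisting of a root and a vector of square length $12$. The vector $z_e/5\in Y^*$ has square length $\frac12$, so it is half a root $\alpha$, and $\sprod h\alpha=5$. Such a root is $W$-conjugate to $(1,0,0,0;0^5)$, for which $\kappa(\alpha)=7$ and $\sprod{\delta_V}\alpha=10$. This contradicts \eqref{eq: nine2}.

If there is a factor $A_4$, then $5$ divides $I$, so $L$ is $A_4$, $A_4+A_3$ or $A_4+A_2+A_1$. In the first case $Y$ is the root lattice $A_4$. Then $\abs{z_e/5}^2=\frac25$ is less than the minimum $\frac45$ of $Y^*$. In the other two cases $z_e$ is conjugate to $\varpi_5/2$ or $\varpi_6/2$, by the proof of Lemma \ref{lem: extremal}. The ratio in \eqref{eq: nine2} is then $\frac7{10}$ or $\frac23$. Hence $\frac1{10}$ is not a pole.

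\subsection{}
We now produce the poles. The series for $V(\Z)$ have non-negative coefficients and diverge at $s=1$ \cite{Bh2}, which settles $d=2$.

Let $3\le d\le6$ and $u=u_d$. Let $U_d\subset V$ be the complement of the orbit closures which do not contain $O_d$. It is open, $O_d$ is closed in it, and $U_d\cap V_u^\ge=X_d^0+V_u^+$ by \eqref{eq: stratum}. Suppose that a local factor of $\phi$ is supported in $U_d$. For every active generator $u'$, the orbit closure $GV_{u'}^\ge$ then contains $O_d$. By Lemma \ref{lem: extremal}, the only active generator which is critical at $\frac12-\frac1d$ is $u$. Corollary \ref{cor: leading} and Theorem \ref{thm: main}(2) give
\begin{equation}\label{eq: residue}
\operatorname*{Res}_{s=\frac12-\frac1d}Z(\phi,s)=-Z_u(\phi_u,\delta_{V_u^0}-\mu_d),\qquad\mu_d=(\tfrac12+\tfrac1d)\delta_V-\delta_{\varpi_d}.
\end{equation}
If this is non-zero, then $Z(\hat\phi,s)$ has a pole at $\frac12+\frac1d$. By \eqref{eq: xi}, so does some $\xi_i(\hat\phi_{\fin},s)$.

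The group $G_u$ acts faithfully on $V_u^0$. Indeed, the kernel is central in $G_u$ and fixes the triple, hence acts trivially on $\g'_u$, and $G'_u$ is adjoint. This identifies $G_u$ in each case below.

For $d=5,6$, $G_u$ is the diagonal torus of the seven-dimensional space $V_u^0$, and $Z_u$ is a multiple Tate integral. The weights are $[1;35]$ for $d=5$ or $[1;45]$ for $d=6$, followed by $[2;25]$, $[2;34]$, $[3;15]$, $[3;24]$, $[4;14]$, $[4;23]$. In this basis
\[
\mu_5=(2,\tfrac75,\tfrac35,\tfrac45,\tfrac65,\tfrac75,\tfrac35),\qquad
\mu_6=(\tfrac23,1,\tfrac23,1,\tfrac23,\tfrac23,1).
\]

For $d=4$, the space $V_u^0$ consists of three scalars $[2;25]$, $[2;34]$, $[3;15]$ and three plane vectors
\[
w_1=([1;35],[1;45]),\qquad w_2=([3;23],[3;24]),\qquad w_3=([4;13],[4;14]).
\]
In the basis formed by the characters of the scalars and of $\det(w_i,w_j)$, $ij=12,13,23$, we have $\mu_4=(2,\frac12,\frac12;1,\frac32,2)$ and $\delta_{V_u^0}=(1^6)$.

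The image of $\GL_2\times\Mlt^3$ acts simply transitively on triples of pairwise independent plane vectors. For the standard lattice, the finite part of this zeta function is
\begin{equation}\label{eq: three}
\zeta(s_1)\zeta(s_2)\zeta(s_3)\zeta(s_1+s_2+s_3-1).
\end{equation}
To check this, note that the $p$-adic integral orbits correspond to a vertex of the tree of $\mathrm{PGL}_2(\Q_p)$, with three ends marked, together with the contents of the three vectors. For primitive vectors, the valuations of the determinants are the distances from the vertex to the three geodesics joining the ends. With $z_i=p^{-s_i}$ and $z=z_1z_2z_3$, the sum over the vertices is
\[
\frac{1-2z+(1-z)\sum_iz_i/(1-z_i)}{1-pz}=\frac{\prod_{i<j}(1-z_iz_j)}{(1-pz)\prod_i(1-z_i)}.
\]
The sum over the contents cancels the numerator.

For $d=4,5,6$ take $\phi_{\fin}=\one_{V(\hat\Z)}$, and let $\phi_\infty\in C_c^\infty(U_d(\R))$ be non-negative and positive at a point of $X_d^0(\R)$. The real factor of $\phi_u$ is then non-negative, non-zero and compactly supported in $X_d^0(\R)$. So \eqref{eq: residue} is a non-zero multiple of
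\begin{align*}
&\zeta(-1)^2\zeta(\tfrac12)^2\zeta(0)\zeta(-\tfrac12)\zeta(-\tfrac52)&&(d=4),\\
&\zeta(-1)\zeta(-\tfrac25)^2\zeta(\tfrac25)^2\zeta(\tfrac15)\zeta(-\tfrac15)&&(d=5),\\
&\zeta(\tfrac13)^4\zeta(0)^3&&(d=6).
\end{align*}
None of these vanishes.

\subsection{}
Let $d=3$. The space $V_u^0$ consists of a scalar $[2;34]$, two plane vectors $w_1=([1;35],[1;45])$ and $w_2=([2;15],[2;25])$, and a pair $(A,B)$ of $2\times2$ matrices. The Pl\"ucker coordinates of $(A,B)$ are the coefficients of two binary quadratic forms $Q_1,Q_2$ with a common discriminant $D$. The fundamental invariants are the scalar, $Q_1(w_1)$, $Q_2(w_2)$ and $D$. In the corresponding basis,
\[
\mu_3=(\tfrac13;\tfrac53,2,\tfrac56).
\]

\begin{lemma}\label{lem: cubelocal}
No non-zero distribution on $V_u^0(\Q_p)$ of type $\delta_{V_u^0}-\mu_3$ is supported outside $X_3^0$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: local} it suffices to find, for each singular $e$, a cocharacter $z$ of its stabilizer with $\sprod{\mu_3}z\ne\tr(z|\Nor_e)$. If the scalar, $w_1$ or $w_2$ vanishes, let $z$ scale it. The two numbers are then $(\frac13,1)$, $(\frac{10}3,2)$ or $(4,2)$. If $A$ and $B$ are dependent, we may assume that $B=0$ and scale $B$. Then $\sprod{\mu_3}z=\frac{16}3$ is not an integer.

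In the remaining cases we fix $w_1=w_2=(1,0)$ and divide by the free action of $\SL_2$ on $(A,B)$. We are left with non-zero pairs of forms $Q_i=(a_i,b_i,c_i)$ of equal discriminant, where $a_i=Q_i(w_i)$. They are acted on by unipotent substitutions, and by a torus whose rational cocharacters have weights $(m+n_i,m,m-n_i)$ on $Q_i$.

If $Q_i=0$, or if $D\ne0$ and $a_i=0$, we may assume that $a_i=c_i=0$. Take $n_i=1$ and the other parameters zero. The trace is $0$ or $1$, whereas $\sprod{\mu_3}z$ is $\frac53$ or $2$. Otherwise $D=0$, and we may assume that each $Q_i$ is $(a_i,0,0)$ or $(0,0,c_i)$. Take $m=1$, and $n_i=-1$ or $1$ accordingly. In the four cases the traces are $2,3,3,4$, whereas $\sprod{\mu_3}z$ is $\frac53,5,\frac{17}3,9$.
\end{proof}

Let $S$ be a finite non-empty set of primes. Let $\eta\in\swrz(V_u^0(\A))$ be the Gaussian times the characteristic function of the integral points for which $Q_1(w_1)Q_2(w_2)$ is a unit at each $p\in S$. We claim that $Z_u(\eta,\mu_3)\ne0$ for large $S$.

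The scalar contributes a non-zero multiple of $\zeta(\frac13)$. The other factor is a combination, with real integrals as coefficients, of the two series
\[
\zeta^S(2s_1)\zeta^S(2s_2)\zeta^S(s_1+s_2+2s_0-1)\sum_{\substack{a_1,a_2\ge1\\(a_1a_2,S)=1}}\frac1{a_1^{s_1}a_2^{s_2}}\sum_{\pm D>0}\frac{r(D,a_1)r(D,a_2)}{\abs D^{s_0}},
\]
where $r(D,a)=\#\{b\bmod2a\mid b^2\equiv D\bmod4a\}$ (cf.\ \cite{We}). Here the first two zeta factors account for the contents of the $w_i$. The third arises because a Pl\"ucker vector of content $n$ comes from $\sum_{l|n}l$ classes of pairs $(A,B)$ modulo $\SL_2(\Z)$.

We evaluate at $(s_1,s_2,s_0)=(\frac53,2,\frac56)$. The real integrals converge there, since $D$ has degree $4<6$, and they are positive. The inner series has coefficients periodic modulo $N=4a_1a_2$, and $r(D,a)\ll a^\varepsilon\gcd(D,a)^{1/2}$. Expressing it through Hurwitz zeta functions, we find that for $\Re s_0>0$ and $s_0\ne1$ it is
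\[
\ll N^\varepsilon\sum_{D\le N}\gcd(D,N)D^{-\Re s_0}\ll N^{\max(0,1-\Re s_0)+2\varepsilon}.
\]
So the sum over $a_1,a_2$ converges absolutely and gives the analytic continuation to our point. As $S$ increases, it tends to its first term
\[
4^{-5/6}\big(\zeta(\tfrac56)+\zeta(\tfrac56,x)\big),\qquad x=\tfrac14\text{ or }\tfrac34.
\]
This is negative in both cases, because $\zeta(\sigma,x)<x^{-\sigma}-x^{1-\sigma}/(1-\sigma)$ for $0<\sigma<1$. The claim follows.

Let $\psi^S$ be the Gaussian times the characteristic function of the integral points away from $S$. Consider $Z_u(\psi_S\otimes\psi^S,\delta_{V_u^0}-\mu_3+sh_u)$ as a functional in $\psi_S$. By the claim and the functional equation, it does not have a zero at $s=0$. Its leading Laurent coefficient has type $\delta_{V_u^0}-\mu_3$. By Lemma \ref{lem: cubelocal}, applied at one prime at a time, this coefficient is non-zero on some $\otimes_{p\in S}\psi_p$ with $\psi_p\in C_c^\infty(X_3^0(\Q_p))$. We may take $\psi_p$ invariant under $K_p\cap M_u$.

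By \eqref{eq: stratum}, $O_3(\Q_p)$ is a fibre bundle over $K_p/(K_p\cap P_u)$ with fibre $(X_3^0+V_u^+)(\Q_p)$, and it is closed in $U_3(\Q_p)$. Hence $\psi_p=(\phi_p)_u$ for some $\phi_p\in C_c^\infty(U_3(\Q_p))$. With the standard functions at the other places, \eqref{eq: residue} is non-zero. This completes the proof of parts (1) and (2) of Theorem \ref{thm: quintic}.

\subsection{}
It remains to find the order at $\frac23$. Let $\phi=\hat\phi$ be the Gaussian times $\one_{V(\hat\Z)}$. We work at $\lambda=\frac13\delta_V$. By Lemma \ref{lem: extremal}, the function $E(x)=\kappa(x)-\sprod\lambda x$ is non-negative. Its zero set is the union of the critical cones. Let $k$ be their largest dimension. Three coordinates of $\delta_{V_{u_6}^0}-\mu_6$ are zero, so near $u_6$ the function $E$ vanishes on a three-dimensional orthant transversal to $u_6$. Hence $k\ge4$.

Let $\tau$ be a critical cone of dimension $k$, and let $\kappa_\tau$ be the function $\kappa$ for $(G_\tau,V_\tau^0)$. By maximality,
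\begin{equation}\label{eq: strip}
\sprod{\lambda_\tau}y<\kappa_\tau(y)\quad\text{for all non-zero }y\in\tau^\perp.
\end{equation}
Applying this to $\pm y$ and using \eqref{eq: kappaneg}, we see that the generic stabilizer of $V_\tau^0$ contains no non-trivial torus. So $h_\tau$ is Dynkin and belongs to a distinguished orbit of the adjoint group $G'_\tau$, which has rank $8-k\le4$. This orbit is either regular or of type $D_4(a_1)$.

In the regular case $Z_\tau$ is a product of $8-k$ Tate integrals, whose arguments lie in $(0,1)$ by \eqref{eq: strip}. In the other case $k=4$ and $V_\tau^0$ is the space of three plane vectors. Apply \eqref{eq: strip} to $\pm y$, where $y$ has weights $(1,0)$ on two of the vectors and $(0,-1)$ or $(1,0)$ on the third. This gives $0<s_i<1$ and $1<s_1+s_2+s_3<2$. So the four arguments in \eqref{eq: three} lie in $(0,1)$, and the real integral converges, as one sees in polar coordinates.

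Since $\zeta$ is negative on $(0,1)$, the number $Z_\tau(\phi_\tau,\lambda_\tau)$ is non-zero of sign $(-1)^k$ in both cases. There is thus no cancellation in Corollary \ref{cor: leading}. Hence $Z(\phi,s)$ has a pole of order $k$ at $\frac13$, and therefore at $\frac23$. By \eqref{eq: xi} some $\xi_i$ has a pole of order at least $k\ge4$ there. By \eqref{eq: b} and \eqref{eq: bxi} the order is at most four. Theorem \ref{thm: quintic} is proved. \qed

\begin{thebibliography}{JLR}

\bibitem[Ar1]{Ar1} J. Arthur, \emph{A trace formula for reductive groups I}, Duke Math. J. \textbf{45} (1978), 911--952.

\bibitem[Ar2]{Ar2} J. Arthur, \emph{The trace formula in invariant form}, Ann. of Math. \textbf{114} (1981), 1--74.

\bibitem[AK]{AK} M. Asgari and K. Kaveh, \emph{On combinatorics of the Arthur trace formula, convex polytopes, and toric varieties}, arXiv:2103.16837.

\bibitem[Bh1]{Bh1} M. Bhargava, \emph{Higher composition laws IV: The parametrization of quintic rings}, Ann. of Math. \textbf{167} (2008), 53--94.

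\bibitem[Bh2]{Bh2} M. Bhargava, \emph{The density of discriminants of quintic rings and fields}, Ann. of Math. \textbf{172} (2010), 1559--1591.

\bibitem[CM]{CM} D. Collingwood and W. McGovern, \emph{Nilpotent orbits in semisimple Lie algebras}, Van Nostrand Reinhold, 1993.

\bibitem[Dy]{Dy} E. B. Dynkin, \emph{Semisimple subalgebras of semisimple Lie algebras}, Mat. Sbornik \textbf{30} (1952), 349--462.

\bibitem[FL]{FL} T. Finis and E. Lapid, \emph{On the convergence of zeta functions of prehomogeneous vector spaces}, arXiv preprint, May 2024.

\bibitem[Ig]{Ig} J. Igusa, \emph{Some results on $p$-adic complex powers}, Amer. J. Math. \textbf{106} (1984), 1013--1032.

\bibitem[JLR]{JLR} H. Jacquet, E. Lapid and J. Rogawski, \emph{Periods of automorphic forms}, J. Amer. Math. Soc. \textbf{12} (1999), 173--240.

\bibitem[KY]{KY} A. Kable and A. Yukie, \emph{On the number of quintic fields}, Invent. Math. \textbf{160} (2005), 217--259.

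\bibitem[Ke]{Ke} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. \textbf{108} (1978), 299--316.

\bibitem[Ki]{Ki} T. Kimura, \emph{Introduction to prehomogeneous vector spaces}, Transl. Math. Monogr. \textbf{215}, Amer. Math. Soc., 2003.

\bibitem[Le]{Le} J. Levy, \emph{A truncated integral of the Poisson summation formula}, Canad. J. Math. \textbf{53} (2001), 122--160.

\bibitem[Lu]{Lu} G. Lusztig, \emph{Study of perverse sheaves arising from graded Lie algebras}, Adv. Math. \textbf{112} (1995), 147--217.

\bibitem[Oz]{Oz} I. Ozeki, \emph{On the microlocal structure of the regular prehomogeneous vector space associated with $\SL(5)\times\GL(4)$}, Publ. RIMS \textbf{26} (1990), 539--584.

\bibitem[Sak]{Sak} Y. Sakellaridis, \emph{The Schwartz space of a smooth semi-algebraic stack}, Selecta Math. \textbf{22} (2016), 2401--2490.

\bibitem[Sa]{Sa} F. Sat\=o, \emph{Zeta functions in several variables associated with prehomogeneous vector spaces I}, Tohoku Math. J. \textbf{34} (1982), 437--483.

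\bibitem[SS]{SS} M. Sato and T. Shintani, \emph{On zeta functions associated with prehomogeneous vector spaces}, Ann. of Math. \textbf{100} (1974), 131--170.

\bibitem[Sh1]{Sh1} T. Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan \textbf{24} (1972), 132--188.

\bibitem[Sh2]{Sh2} T. Shintani, \emph{On zeta-functions associated with the vector space of quadratic forms}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{22} (1975), 25--65.

\bibitem[TY]{TY} K. Tajima and A. Yukie, \emph{On the GIT stratification of prehomogeneous vector spaces III}, arXiv:2009.04031.

\bibitem[Vi]{Vi} \`E. B. Vinberg, \emph{The Weyl group of a graded Lie algebra}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976), 488--526.

\bibitem[We]{We} J. Wen, \emph{Bhargava integer cubes and Weyl group multiple Dirichlet series}, arXiv preprint, 2013.

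\bibitem[Wr]{Wr} D. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms I}, Math. Ann. \textbf{270} (1985), 503--534.

\bibitem[Yu]{Yu} A. Yukie, \emph{Shintani zeta functions}, London Math. Soc. Lecture Note Ser. \textbf{183}, Cambridge Univ. Press, 1993.

\bibitem[Zy]{Zy} M. Zydor, \emph{Periods of automorphic forms over reductive subgroups}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{55} (2022), 141--183.

\end{thebibliography}

\end{document}
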